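\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{applemma}{Lemma}
\renewcommand{\theapplemma}{A.\arabic{applemma}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Tb}{\overline{T}}
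\newcommand{\ct}{\mathbin{\lrcorner}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Fr}{\mathrm{Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Euler systems as contractions]{Euler systems of every rank are contractions of a single Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a $p$-adic Galois representation, or a family of them, whose natural Euler system rank is $d$. Rubin and Perrin-Riou showed how to contract an Euler system of rank $d$ to Euler systems of smaller rank. We prove the converse, under mild hypotheses on the residual representation: every Euler system of rank $1\le r\le d$ is a contraction of one fixed system of rank $d$. The result is integral and has no error terms. It determines which cohomology classes extend to Euler systems, and it shows that Euler systems lift along deformations of $T$.

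We also treat the unbounded Euler systems which occur at non-ordinary primes. Any such system with the expected local condition and growth comes from a bounded system of rank $d$, and so splits into bounded signed Euler systems.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The setting}
Let $p$ be an odd prime and $K$ a number field whose class number $h_K$ is prime to $p$. Let $R$ be a \emph{coefficient ring}, that is, a complete Noetherian local ring with finite residue field $k$ of characteristic $p$. Let $T$ be a free $R$-module of rank $n$ with a continuous action of $G_K$. We suppose that it is unramified outside a finite set $S$ of primes containing those above $p$, and put $\Tb=T\otimes_Rk$. We always assume the following.
\begin{itemize}
\item[\textbf{(H1)}] $\Tb$ is absolutely irreducible.
\item[\textbf{(H2)}] Some $\sigma\in G_{K(\mu_{p^\infty})}$ acts on $\Tb$ by a scalar different from $1$.
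\item[\textbf{(H3)}] There is no non-zero symmetric $G_K$-equivariant pairing $\Tb\times\Tb\to k(1)$.
\end{itemize}
These hold for the Tate module of an elliptic curve, for a Rankin--Selberg product of two modular forms, and for the spin representation of a Siegel form of genus two, provided the residual image of $G_{K(\mu_{p^\infty})}$ contains $\mathrm{SL}_2(\mathbb F_p)$, the image of $\mathrm{SL}_2(\mathbb F_p)^2$, or $\mathrm{Sp}_4(\mathbb F_p)$ respectively. In the second case \textbf{(H3)} holds because the multiplier of the invariant form is even. They also hold for $\Zp(1)\otimes\chi$, if $K$ has a real place and $\overline\chi$ is non-trivial on $G_{K(\mu_p)}$.

For a prime $\ell\notin S$ put $e_\ell=\dim\Tb/(\Fr_\ell-1)\Tb$. Euler systems are indexed by the set $\cN$ of square-free products of primes in
\[
\cP=\{\ell\notin S:\ \mathrm N\ell\equiv1\bmod p,\ \ e_\ell\le1\}.
\]
This set contains the primes used in the theory of Kolyvagin systems \cite{MR04}.

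We fix local conditions $\cF$ at $S$, in the sense of \S\ref{S:local}. They give Selmer complexes $C_m$ for $m\in\cN$, all with the same Euler characteristic $d$. If no condition is imposed above $p$ and the unramified condition is imposed elsewhere, then $d$ is the rank of the minus part of $\mathrm{Ind}_K^\QQ T$. The maximal minors of the $C_m$ form an Euler system $\beta$ of rank $d$, the \emph{basic} Euler system (\S\ref{S:basic}). We write $\ES_r(T)$ for the module of Euler systems of rank $r$.

\subsection{Main results}

\subsubsection*{The converse of rank reduction}
Rubin \cite{Rub96} and Perrin-Riou \cite{PR98} lower the rank of an Euler system by contracting it with a compatible family of functionals. Geometry often supplies Euler systems of rank one when $d>1$, and the question is whether they arise in this way.

Lei, Loeffler and Zerbes conjectured that the Beilinson--Flach systems do, with $d=2$, and suggested that such ``shadows'' might occur elsewhere \cite[\S8]{LLZ14}; see also \cite{LZ20}. B\"uy\"ukboduk, Lei, Loeffler and Venkat \cite[Theorem A]{BLLV} proved a form of that conjecture for the bottom class. They work over the fraction field of the distribution algebra and assume that certain $p$-adic $L$-functions do not vanish. B\"uy\"ukboduk and Lei \cite{BL18} constructed rank two systems for twisted symmetric squares. Our first theorem answers the question for all Euler systems, whatever their origin.

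\begin{lthm}\label{thmA}
Suppose that $R$ is flat over $\Zp$, and let $1\le r\le d$. For every $c\in\ES_r(T)$ there is a Perrin-Riou functional $\Phi$ of rank $d-r$ such that
\[
c_m=\Phi_m\ct\beta_m\qquad\text{for all }m\in\cN.
\]
\end{lthm}

The case $r=d$ compares Euler systems with determinants. Under various hypotheses this comparison is the subject of \cite{BS21,BSS18,BB25}; see also \cite{HR26}, which concerns arguments without big image hypotheses. We claim no novelty for that case. The new case is $r<d$, where the classes no longer lie on a line and a divisibility of ideals cannot describe them.

\subsubsection*{Extending and deforming Euler systems}

\begin{lthm}\label{thmB}
Suppose that $R$ is flat over $\Zp$, and let $1\le r\le d$.
\begin{enumerate}
\item[(i)] A class is the bottom class $c_1$ of an Euler system of rank $r$ if and only if it is a contraction of $\beta_1$. If $R$ is a discrete valuation ring and $r=1$, these classes are exactly the elements of $\Fitt_R(H^2(C_1))\cdot H^1(C_1)$.
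\item[(ii)] Let $R'\to R$ be a surjection of coefficient rings, and let $(T',\cF')$ be a lift of $(T,\cF)$ to $R'$. Then $\ES_r(T')\to\ES_r(T)$ is surjective.
\end{enumerate}
\end{lthm}

Thus, over a discrete valuation ring, Kolyvagin's bound is the only obstruction to extending a class to an Euler system. To illustrate (ii), suppose that $H^2(K_v,\Tb)=0$ for all $v\in S$. Then every Euler system for $T$ extends to a bounded Euler system over the cyclotomic $\Zp$-extension, and even over the universal deformation unramified outside $S$. No ordinarity is needed. Deformations of Kolyvagin systems were studied in \cite{Buy13}. For Kato's Euler system, Nakamura \cite{Nak20} and Colmez--Wang \cite{CW21} construct a canonical lift. Our lifts are not canonical.

\subsubsection*{Analytic Euler systems and signed splitting}
Now let $K=\QQ$ and $R=\Lambda=\cO[[t]]$, with $\cO$ the ring of integers of a finite extension $E/\Qp$. Let $\cH$ be the ring of power series over $E$ converging on the open unit disc. At a crystalline prime, Perrin-Riou's regulator has the form $\cL=M\cdot\Col$. Here $\Col$ is a vector of bounded Coleman maps, and $M$ is a logarithmic matrix over $\cH$ whose rows have slopes $h_1,\dots,h_n$ (Definition \ref{def:reg}).

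For $I\subseteq\{1,\dots,n\}$ put $\cL_I=\bigwedge_{i\in I}\cL_i$ and $h_I=\sum_{i\in I}h_i$. Let $G_I\in\cH$ be the greatest common divisor of the coefficients of $\cL_I$.

\begin{lthm}\label{thmC}
Suppose that $H^0(\Qp,\Tb)=H^2(\Qp,\Tb)=0$, that $\cF$ imposes no condition at $p$, and that $\#I=d-1$. Let $c$ be an analytic Euler system of rank one which is killed by $\cL_i$ for all $i\in I$.
\begin{enumerate}
\item[(i)] If $G_Ic=O(\log^{h_I})$, there is a unique $z\in\ES_d(T)\otimes\Qp$ with $G_Ic=\cL_I\ct z$. Consequently
\[
G_Ic=\sum_{\#J=d-1}\det(M_{I,J})\,c_J,\qquad c_J=\Col_J\ct z,
\]
where $c_J$ is a bounded Euler system killed by $\Col_j$ for all $j\in J$.
\item[(ii)] If $G_Ic=o(\log^{h_I})$, then $c=0$.
\end{enumerate}
\end{lthm}

For $d=2$, this is the shape of Conjectures 3.5.1 and 5.3.1 of \cite{BLLV}, taken one Euler system at a time. The signed splittings in \cite{BL16,CLW26}, and the partial one in \cite{BLLV}, concern Beilinson--Flach classes. Theorem \ref{thmC} uses no interpolation property, and it applies in every rank.

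\subsection*{Method and scope}
We twist $T$ by tame characters whose conductors are primes with \emph{invertible} Euler factor. A commutator computation shows that these twists move the Selmer complex in enough directions (\S\ref{S:twist}). After patching, its maximal minors have the largest possible depth, so the complexes of Buchsbaum--Rim type attached to it are acyclic (\S\ref{S:patch}). Primes with non-invertible Euler factor destroy this acyclicity. We restore it on a blow-up, and the norm relations allow us to descend (\S\ref{S:class}).

The patching follows Taylor--Wiles \cite{TW95}. Limits over auxiliary primes were applied to Euler systems in \cite{Swe20,LZ25}. Controlling a pairing by Frobenius elements in a Heisenberg extension is an idea going back to R\'edei; compare \cite{Smi17}.

We do not prove the reverse divisibility in the main conjectures of \cite{BLLV}. That amounts to deciding whether a suitably normalised $z$ is a \emph{unit} multiple of $\beta$. The Euler system axioms cannot detect this.

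\section{Review on Selmer complexes and Euler systems}

We use that the Galois cohomology complexes of finite free modules over coefficient rings are perfect and commute with derived base change \cite[1.6.5]{FK06}, \cite{Nek06}. A star denotes the linear dual. A superscript $\iota$ on a group algebra means that the Galois group acts through the inverse of the tautological character.

\subsection{Local conditions}\label{S:local}
For $v\in S$, let $\Omega_v$ be the completed group algebra over $R$ of the Galois group of the unramified $\Zp$-extension of $K_v$.

\begin{defn}
A \emph{local condition} at $v$ is a complex $U_v$ of finite free $\Omega_v$-modules in degrees $0$ and $1$, with a map $U_v\to C^\bullet(K_v,T\otimes\Omega_v^\iota)$. We require that $U_v\otimes k\to C^\bullet(K_v,\Tb)$ be bijective on $H^0$ and injective on $H^1$. We write $\cF_v\subseteq H^1(K_v,\Tb)$ for the image.
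\end{defn}

The following are local conditions in this sense.
\begin{itemize}
\item No condition, if $H^2(K_v,\Tb)=0$.
\item The unramified condition at $v\nmid p$, if $T^{I_v}$ is a direct summand of $T$ with reduction $\Tb^{I_v}$.
\item The Greenberg condition given by a $G_{K_v}$-stable direct summand $T^+$, if $H^2(K_v,\Tb^+)=H^0(K_v,\Tb/\Tb^+)=0$.
\item Any direct summand of $H^1(K_v,T\otimes\Omega_v^\iota)$, if $H^0(K_v,\Tb)=H^2(K_v,\Tb)=0$.
\end{itemize}

\subsection{Selmer complexes}
Let $K(\ell)$ be the maximal $p$-extension of $K$ in the ray class field modulo $\ell$. Since $p\nmid h_K$, it is totally ramified at $\ell$, and its Galois group $\Delta_\ell$ is the $p$-part of $(\cO_K/\ell)^\times/\cO_K^\times$. For $m\in\cN$, let $K(m)$ be the compositum of the $K(\ell)$ with $\ell\mid m$. Put
\[
\Delta_m=\prod_{\ell\mid m}\Delta_\ell,\qquad R_m=R[\Delta_m],\qquad R_\infty=\varprojlim_mR_m,\qquad T_m=T\otimes R_m^\iota .
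\]
With $\Sigma=S\cup\{\ell\mid m\}$, define
\[
C_m=\mathrm{Cone}\Big(C^\bullet(G_{K,\Sigma},T_m)\oplus\bigoplus_{v\in S}U_v\otimes_{\Omega_v}R_m\longrightarrow\bigoplus_{v\in S}C^\bullet(K_v,T_m)\Big)[-1].
\]
Then $H^1(C_m)\subseteq H^1(K(m),T)$ is the Selmer group for $\cF$, with no condition at the primes dividing $m$.

\begin{lemma}\label{lem:complex}
\begin{enumerate}
\item[(i)] $C_m$ is represented by a map $A\colon P\to Q$ of finite free $R_m$-modules in degrees $1$ and $2$. The difference $\operatorname{rank}P-\operatorname{rank}Q$ equals
\[
d=\sum_{v\in S}\big(\dim\cF_v-\dim H^0(K_v,\Tb)\big)-\sum_{v\mid\infty}\dim H^0(K_v,\Tb).
\]
\item[(ii)] The map $H^2(C_m\otimes^{\mathbf L}k)\to\bigoplus_{\ell\mid m}H^2(K_\ell,\Tb)$ is surjective.
\item[(iii)] For $m\ell\in\cN$ there is an exact triangle, with last term in degrees $1$ and $2$,
\[
C_m\longrightarrow C_{m\ell}\otimes^{\mathbf L}R_m\longrightarrow\big[T_m(-1)\xrightarrow{1-\Fr_\ell}T_m(-1)\big].
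\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \textbf{(H2)}, neither $\Tb$ nor $\Tb^*(1)$ has non-zero invariants. So $H^0(C_m\otimes^{\mathbf L}k)=0$, and $H^3_c(G_{K,\Sigma},\Tb)=0$ by Poitou--Tate duality. Consider the triangle
\[
R\Gamma_c(G_{K,\Sigma},\Tb)\longrightarrow C_m\otimes^{\mathbf L}k\longrightarrow\bigoplus_{v\in S}U_v\otimes k\ \oplus\ \bigoplus_{\ell\mid m}R\Gamma(K_\ell,\Tb).
\]
It gives (ii), and shows that $C_m\otimes^{\mathbf L}k$ has no cohomology above degree $2$. A minimal free model of $C_m$ therefore lies in degrees $1$ and $2$. The Euler characteristic formulae give the value of $d$. Part (iii) is the localisation triangle at $\ell$.
\end{proof}

If $\ell\in\cP$ and $e_\ell=0$, then $R\Gamma(K_\ell,\Tb)$ and the last term in (iii) are acyclic. Allowing ramification at such a prime does not change the Selmer complex of a representation unramified there.

\subsection{Euler systems and Perrin-Riou functionals}
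Put
\[
F_m=H^{-1}(C_m^*)=\coker(A^*\colon Q^*\to P^*),
\]
so that $H^1(C_m)=F_m^*$. Lemma \ref{lem:complex}(iii) gives surjections $F_{m\ell}\to F_m$. A \emph{class of rank $r$} is an element of
\[
\big(\textstyle\bigwedge^rF_m\big)^*=\ker\big(\bigwedge^rP\to\bigwedge^{r-1}P\otimes Q\big).
\]
For $r=1$ this is $H^1(C_m)$. If $R$ is a discrete valuation ring flat over $\Zp$, it is Rubin's lattice \cite{Rub96} in $\Qp\otimes\bigwedge^rH^1(C_m)$.

Put $P_\ell(X)=\det(1-\Fr_\ell^{-1}X\mid T^*(1))$. Write $\sigma_\ell$ for the image of the arithmetic Frobenius $\Fr_\ell$ in $\Delta_m$, when $\ell\nmid m$. Then $P_\ell(\sigma_\ell^{-1})$ is the determinant of $1-\Fr_\ell$ on $T_m(-1)$.

\begin{defn}
An \emph{Euler system of rank $r$} is a family $(c_m)_{m\in\cN}$ of classes of rank $r$ with the following property. If $m\ell\in\cN$ and $\xi\in\bigwedge^rF_{m\ell}$ has image $\bar\xi\in\bigwedge^rF_m$, then the image of $c_{m\ell}(\xi)$ in $R_m$ is $P_\ell(\sigma_\ell^{-1})\,c_m(\bar\xi)$.

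A \emph{Perrin-Riou functional} of rank $j$ is an element $\Phi\in\varprojlim_m\bigwedge^jF_m$.
\end{defn}

For $r=1$ this is the usual corestriction relation. The contraction
\[
(\Phi\ct c)_m(\xi)=c_m(\Phi_m\wedge\xi)
\]
is an Euler system of rank $r-j$.

\subsection{The basic Euler system}\label{S:basic}
We recall the determinantal construction of Burns--Sano \cite{BS21}. Suppose $d\ge1$. A basis of $\det P\otimes\det Q^*$ gives the class of rank $d$
\begin{equation}\label{eq:beta}
\beta_m(\xi_1\wedge\dots\wedge\xi_d)=\det\big((A,\xi_1,\dots,\xi_d)\colon P\to Q\oplus R_m^d\big),\qquad\xi_i\in P^*.
\end{equation}
By Lemma \ref{lem:complex}(iii), $C_{m\ell}\otimes^{\mathbf L}R_m$ is represented by a block triangular map with diagonal blocks $1-\Fr_\ell$ and $A$. Cancelling the two copies of $T_m(-1)$ identifies its determinant line with that of $C_m$. These identifications are compatible, and the inverse limit of the lines is free of rank one over $R_\infty$. Fix a basis of it. The formula for a block triangular determinant shows that $\beta=(\beta_m)$ is an Euler system of rank $d$.

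\section{Twisting by tame characters}\label{S:twist}

We fix $m\in\cN$, and put $\Sigma=S\cup\{v\mid m\}$ and $L=K(\Tb,\mu_{p^\infty})$.

\subsection{Auxiliary primes}\label{S:aux}
Fix a basis of $\Zp(1)$. For $a\in K^\times$, let $\kappa_a\colon G_{K(\mu_{p^\infty})}\to\Zp$ be its Kummer character. Replace $\sigma$ by $\lim_j\sigma^{p^{j!}}$. It acts on $\Tb$ by the same scalar as before, and now $\kappa_a(\sigma)=0$ for all $a$.

Let $\mathcal G$ be the set of $g\in G_L\sigma$ such that $\kappa_a(g)=0$ for all $a\in\cO_K^\times$. For $g\in\mathcal G$ and a prime $v$, put $\kappa_v(g)=\kappa_a(g)/h_K$, where $a$ generates $v^{h_K}$.

Let $L_0=K(\Tb,\mu_p)$. For $i=0,1$, let $L_{i+1}$ be the maximal elementary abelian $p$-extension of $L_i$ unramified outside $\Sigma$. Then $L_2/K$ is finite and Galois.

\begin{lemma}\label{lem:primes}
Let $g\in\mathcal G$ and $\nu\ge1$. There are infinitely many $\ell\in\cP\setminus\Sigma$ such that $e_\ell=0$, a Frobenius element at $\ell$ agrees with $g$ on $L_2$, and there is a surjection $\chi\colon\Delta_\ell\to\ZZ/p^\nu$ with
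\[
\chi(\sigma_v)\equiv\kappa_v(g)\pmod{p^\nu}\qquad\text{for all }v\in\Sigma.
\]
\end{lemma}

\begin{proof}
By Chebotarev's theorem, choose $\ell$ with Frobenius $g$ on the field generated over $L_2$ by the $p^\nu$-th roots of all $\Sigma$-units of $K$. Then $\mathrm N\ell\equiv1\bmod p^\nu$, and $e_\ell=0$ by \textbf{(H2)}. The $p^\nu$-th power residue symbol is a surjection $(\cO_K/\ell)^\times\to\ZZ/p^\nu$ which sends each $\Sigma$-unit $a$ to $\kappa_a(g)$. It kills $\cO_K^\times$, and so gives the required $\chi$.
\end{proof}

Choose $g_1,\dots,g_s\in[G_L,G_L]\,\sigma$ whose images exhaust the image of this coset in $\Gal(L_2/K)$. All Kummer characters vanish on these elements. In particular they lie in $\mathcal G$.

\subsection{First order variation of Selmer groups}\label{S:first}
Let $\ell_i$ be a prime attached to $g_i$ by Lemma \ref{lem:primes}, for any $\nu$, and let $\chi_i$ be the reduction modulo $p$ of its character. Then $\chi_i$ is ramified at $\ell_i$ and \emph{vanishes on $G_{K_v}$ for every $v\in\Sigma$}.

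Let $k'/k$ be finite and put $V=\Tb\otimes k'$. Choose arbitrary subspaces $\cF'_v\subseteq H^1(K_v,V)$ for $v\in\Sigma$. Let $C$ be the Selmer complex of $V$ whose local condition at $v$ has cohomology $H^0(K_v,V)$ in degree $0$ and $\cF'_v$ in degree $1$. Then $H^1(C)$ is the Selmer group $\Sel$ defined by the $\cF'_v$. The group $H^2(C)$ is the cokernel of $\bigoplus_v\cF'_v\to H^2_c(G_{K,\Sigma},V)$. By Poitou--Tate duality, it is dual to the Selmer group $\Sel^\perp\subseteq H^1(G_{K,\Sigma},V^*(1))$ defined by the orthogonal complements of the $\cF'_v$.

Let $V_i$ be the twist of $V\otimes k'[\epsilon]$ by $1-\epsilon\chi_i$, where $\epsilon^2=0$. At each $v\in\Sigma$ this is the constant deformation of $V$, and we give it the constant deformation of the local condition. Its Selmer complex is an extension of $C$ by $C$. Let $\partial_i\colon H^1(C)\to H^2(C)$ be the connecting map.

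\begin{proposition}\label{prop:nondeg}
If $x\in\Sel$ and $y\in\Sel^\perp$ are non-zero, then $\langle\partial_ix,y\rangle\ne0$ for some $i$.
\end{proposition}

\begin{proof}
Represent $x$ and $y$ by cocycles on $G_{K,\Sigma}$. Their cup product is locally trivial at every $v\in\Sigma$. As $p\nmid 2h_K$, the group $H^2(G_{K,\Sigma},\mu_p)$ injects into $\bigoplus_{v\in\Sigma}H^2(K_v,\mu_p)$. Hence $x\cup y=dw$ for a cochain $w\colon G_{K,\Sigma}\to k'(1)$, that is,
\begin{equation}\label{eq:w}
w(gh)=w(g)+g\,w(h)-\langle x(g),g\,y(h)\rangle.
\end{equation}
Both $x$ and $y$ are homomorphisms on $G_{L_0}$, so they vanish on $G_{L_1}$. Then $w$ is a homomorphism on $G_{L_1}$, so it vanishes on $G_{L_2}$. It follows that $x$, $y$ and $w$ factor through $\Gal(L_2/K)$. For $g\in G_L\sigma$ put
\[
\theta(g)=w(g)-\langle(g-1)^{-1}x(g),\,y(g)\rangle.
\]

We first show that $\langle\partial_ix,y\rangle\ne0$ if $\theta(g_i)\ne0$. Write $\ell=\ell_i$ and $\chi=\chi_i$. On $G_{K_\ell}$ we have $x=da$, where $a=(g_i-1)^{-1}x(g_i)$. Lift $x$ and its local data to $V_i$ constantly in $\epsilon$, and take the coboundary. Up to sign, this represents $\partial_ix$ by the cocycle $\chi\cup x$ with local primitives
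\[
b_v=0\quad(v\in\Sigma),\qquad b_\ell=-\chi\cup a.
\]
Since $\chi\cup x\cup y=d(-\chi\cup w)$, the Poitou--Tate pairing with $y$ is, up to sign,
\[
\sum_{v\in\Sigma\cup\{\ell\}}\inv_v(b_v\cup y+\chi\cup w)=\inv_\ell\big(\chi\cup(w-a\cup y)\big).
\]
On $G_{K_\ell}$, the cocycle $w-a\cup y$ is an unramified homomorphism whose value on Frobenius is $\theta(g_i)$. The character $\chi$ is ramified at $\ell$. By local duality, the invariant is non-zero when $\theta(g_i)\ne0$.

It remains to show that $\theta$ does not vanish identically on $[G_L,G_L]\,\sigma$. Let $g,h\in G_L$ and $\gamma=ghg^{-1}h^{-1}$. Then $x(\gamma)=0$ and $y(\gamma)=0$, and \eqref{eq:w} gives
\begin{equation}\label{eq:comm}
\theta(\gamma\sigma)-\theta(\sigma)=w(\gamma)=\langle x(h),y(g)\rangle-\langle x(g),y(h)\rangle.
\end{equation}
The element $\sigma$ is central in $\Gal(L/K)$, and acts on $V$ and $V^*(1)$ by scalars different from $1$. So $H^1(\Gal(L/K),-)$ vanishes on both modules, and $x$ and $y$ are non-zero on $G_L$.

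Let $N\subseteq V\oplus V^*(1)$ be the span of the vectors $(x(g),y(g))$ for $g\in G_L$. It is $G_K$-stable, and by \textbf{(H1)} it surjects onto both summands. Suppose that \eqref{eq:comm} vanishes for all $g$ and $h$. Then $N$ is isotropic for the standard alternating form, and so is a proper submodule. It is therefore the graph of an isomorphism $f\colon V\to V^*(1)$. Isotropy says that the pairing $\langle-,f(-)\rangle$ is symmetric, which contradicts \textbf{(H3)}. Hence $\theta(\sigma)$ or some $\theta(\gamma\sigma)$ is non-zero.
\end{proof}

\section{Patching}\label{S:patch}

We keep $m$ fixed, and put $W=\{v\mid m: e_v=1\}$. We treat two cases together.
\begin{itemize}
\item \emph{Case I}, used for Theorem \ref{thmA}. We put $W^+=W$.
\item \emph{Case II}, used for Theorem \ref{thmC}. Here $K=\QQ$, $H^0(\Qp,\Tb)=H^2(\Qp,\Tb)=0$, and $\cF$ imposes no condition at $p$. We put $W^+=W\cup\{p\}$.
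\end{itemize}
In Case II, $H_p=H^1(\Qp,T\otimes\Omega_p^\iota)$ is free of rank $n$ over $\Omega_p$. Localisation at $p$ gives maps $H_p^*\to F_m$ which are compatible as $m$ varies. So each element of $\bigwedge^jH_p^*$ defines a Perrin-Riou functional.

\subsection{The patched matrix}
For $v\mid m$, choose $\tau_v$ in an inertia group at $v$ such that $\kappa_a(\tau_v)=\operatorname{ord}_v(a)$ for all $a\in K^\times$. It lies in $G_L$. For $v\in W$ put $g_v=\tau_v\sigma\in\mathcal G$.

In Case II, also choose $g_p\in\mathcal G$ with $\kappa_p(g_p)\ne0$ and $\kappa_v(g_p)=0$ for all $v\mid m$. This is possible because $L/\QQ(\mu_{p^\infty})$ is finite, so that $\kappa_p$ is non-zero on $G_L$, and because we may multiply by powers of the $\tau_v$. Put
\[
B_0=R_m[[Z_v: v\in W^+]],\qquad B=B_0[[X_1,\dots,X_s]].
\]

For each $\nu\ge1$, apply Lemma \ref{lem:primes} to the $g_v$ and to $g_1,\dots,g_s$, choosing distinct primes. Let $\fl_\nu\in\cN$ be their product. Send the element $1$ of each group $\ZZ/p^\nu$ to the corresponding $1+Z_v$ or $1+X_i$. We obtain a surjection
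\[
R_{m\fl_\nu}\longrightarrow B^{(\nu)}=B/\big((1+Z_v)^{p^\nu}-1,\ (1+X_i)^{p^\nu}-1\big).
\]
For $v\in\Sigma$ we have $\kappa_v(g_i)=0$ for $1\le i\le s$. So the restriction of $T_{m\fl_\nu}\otimes B^{(\nu)}$ to $G_{K_v}$ comes by base change from a representation over $B_0$ which does not depend on $\nu$. For $v\in W^+$, let $D_v^\bullet$ be a minimal free complex over $B_0$ computing its cohomology. In Case II, $D_p^\bullet$ is $H_p\otimes_{\Omega_p}B_0$, placed in degree $1$.

For $v\mid m$, choose a generator $\delta_v$ of $\Delta_v$ and put $y_v=\delta_v-1$. With $\sigma_v\in\Delta_{m/v}\subseteq\Delta_m$, put
\[
x_v=P_v\big(\sigma_v^{-1}(1+Z_v)^{-1}\big)\in B_0,
\]
where $Z_v=0$ if $v\notin W$. If $v\notin W$, then $x_v$ is a unit. If $v\in W$, its image in $k[[Z_v]]$ is a non-zero non-unit. In that case Weierstrass division shows that
\begin{equation}\label{eq:flat}
R_m[[Z_v]]\text{ is finite free over the power series ring }R_m[[x_v]].
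\end{equation}
In Case II, the same argument applied to $\sigma_p(1+Z_p)^{\kappa_p(g_p)}-1$ shows that $B$ is flat over $\Omega_p$.

For $v\in W$, the terms of $D_v^\bullet$ have ranks $1,2,1$. By local duality, $H^2(D_v^\bullet)$ is the module of coinvariants of the $(-1)$-twist of the local representation. Since $e_v=1$, this module is $B_0/(x_v,y_v)$. Over a local ring, two surjections from a finite free module onto the same ideal differ by an automorphism. So we can choose bases such that
\[
D_v^1=B_0^2\xrightarrow{\ (x_v,\,y_v)\ }B_0=D_v^2.
\]

\begin{proposition}\label{prop:patch}
Let $c$ be an Euler system of rank $r$. There exist free $B$-modules $P$ and $Q=Q'\oplus B^W$, of ranks $q+d$ and $q$, together with
\begin{itemize}
\item maps $A'\colon P\to Q'$ and $\loc_v\colon P\to D_v^1\otimes B$ for $v\in W^+$;
\item a surjection $\pi\colon P^*\to F_m$, linear over the augmentation $B\to R_m$;
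\item elements $\tilde c_{m'}\in\bigwedge^rP\otimes_{R_m}R_{m'}$ and $\tilde\beta_{m'}\in\bigwedge^dP\otimes_{R_m}R_{m'}$ for $m'\mid m$.
\end{itemize}
With $A=\big(A',((x_v,y_v)\circ\loc_v)_{v\in W}\big)\colon P\to Q$, they satisfy the following.
\begin{enumerate}
\item[(a)] The class $\tilde c_m$ maps to zero in $\bigwedge^{r-1}P\otimes Q$. Up to a unit, $\tilde\beta_m$ is given by \eqref{eq:beta}.
\item[(b)] The image of $\tilde c_m$ in $\bigwedge^rP\otimes R_{m'}$ is $\big(\prod_{v\mid m/m'}x_v\big)\,\tilde c_{m'}$. The same holds for $\tilde\beta$.
\item[(c)] For $\xi\in\bigwedge^rP^*$, the augmentation of $\tilde c_{m'}(\xi)$ is the value of $c_{m'}$ on the image of $\pi\xi$. The same holds for $\tilde\beta$.
\item[(d)] Let $k'/k$ be finite, and let $\lambda_v$ be a quotient map of $D_v^1\otimes k'$ for each $v\in W^+$. Then the map $(A',(\lambda_v\circ\loc_v)_v)$ over $B\otimes_{B_0}k'=k'[[X_1,\dots,X_s]]$ is non-degenerate in the sense of Appendix \ref{app}.
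\end{enumerate}
In Case II, $\pi\circ\loc_p^*$ induces the natural map $H_p^*\to F_m$, and we can also arrange the following.
\begin{enumerate}
\item[(e)] If $\psi\in H_p^*$ kills $c$, then $\psi(\loc_p\tilde c_m)=0$.
\item[(f)] Suppose given $u\in R_\infty$ and $\phi\in\bigwedge^{d-1}H_p^*$ with $u\,\phi\ct\beta=0$. Then $\tilde u\,\loc_p^*(\phi)\ct\tilde\beta_m=0$ for some $\tilde u\in B$ with augmentation $u_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct the data over $B^{(\nu)}$. Let $A\colon P\to Q$ be a minimal model of $C_{m\fl_\nu}\otimes^{\mathbf L}B^{(\nu)}$. Its base change to $R_m$ represents $C_m$, by Lemma \ref{lem:complex}(iii). This gives $\pi$, and shows that $q$ does not depend on $\nu$.

For $v\in W^+$, represent localisation by a map of complexes to $D_v^\bullet\otimes B^{(\nu)}$, and let $\loc_v$ be its component in degree $1$. The components in degree $2$ give a map $Q\to(B^{(\nu)})^W$, which is surjective by Lemma \ref{lem:complex}(ii). Let $Q'$ be its kernel and choose a splitting. Then $A$ has the stated form.

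Let $\tilde c_{m'}$ be the image of $c_{m'\fl_\nu}$, divided by the unit $\prod_{\ell\mid\fl_\nu}P_\ell(\sigma_\ell^{-1})\in R_m^\times$. Define $\tilde\beta_{m'}$ in the same way, and let $\tilde u$ be the image of $u_{m\fl_\nu}$. All assertions except (d) now follow from the definitions and the norm relations.

For (d), fix $i$. Map $B^{(\nu)}$ to $k'[\epsilon]$ by sending $X_i$ to $\epsilon$ and killing the other $X_j$ and the maximal ideal of $B_0$. The Galois representation becomes $V_i$. Each $D_v^\bullet$ becomes $H^\bullet(K_v,V)\otimes k'[\epsilon]$, with zero differentials. Let $E_v$ be the target of $\lambda_v$. The mapping fibre of
\[
[P\to Q]\otimes k'[\epsilon]\longrightarrow\bigoplus_{v\in W^+}\big[E_v\xrightarrow{0}H^2(K_v,V)\big]\otimes k'[\epsilon]
\]
is represented by $(A',(\lambda_v\circ\loc_v)_v)$. It is also the Selmer complex of $V_i$ from \S\ref{S:first}. Here $\cF'_v=\ker\lambda_v$ for $v\in W^+$, and $\cF'_v=\cF_v\otimes k'$ for the other $v\in S$; at the remaining primes of $\Sigma$ the local cohomology vanishes. Thus the coefficient of $X_i$ in this matrix induces $\pm\partial_i$ from the kernel to the cokernel of its constant term. Proposition \ref{prop:nondeg} now gives (d).

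Finally, choose bases of $P$ and $Q'$, and lift all coordinates to $B$. The data then lie in a compact metrisable space which does not depend on $\nu$. Pass to the limit of a convergent subsequence. The kernels of $B\to B^{(\nu)}$ tend to zero, so all the identities hold in the limit. Property (d), the surjectivity of $\pi$ and the property of being a unit depend only on fixed finite quotients, so they hold too.
\end{proof}

\subsection{Acyclicity}
Let $\bG$ be the product over $B_0$ of the projective lines parametrising rank one quotients of $D_v^1$, for $v\in W$. In Case II, include as a further factor the Grassmannian of rank $d-1$ quotients of $D_p^1$. Let $\lambda_v\colon D_v^1\otimes\cO_\bG\to\mathcal E_v$ be the universal quotients.

For a $B_0$-scheme $Y$, write $Y_B=Y\times_{B_0}B$. On $\bG_B$ we have the map of vector bundles
\[
\widetilde A=\big(A',(\lambda_v\circ\loc_v)_v\big)\colon\ P\longrightarrow\widetilde Q=Q'\oplus\bigoplus_{v\in W^+}\mathcal E_v.
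\]
The difference $d'$ of the ranks is $d$ in Case I and $1$ in Case II. The complexes $\cK(\widetilde A,r)$ are recalled in Appendix \ref{app}.

\begin{proposition}\label{prop:exact}
For $1\le r\le d'$ and every morphism $Y\to\bG$, the pullback of $\cK(\widetilde A,r)$ to $Y_B$ is acyclic.
\end{proposition}

\begin{proof}
The scheme $\bG_B$ is proper over the local ring $B$. So each of its closed points lies over a closed point $\lambda$ of $\bG$, with finite residue field $k'$. The morphism $\bG_B\to\bG$ is flat, and its fibre at $\lambda$ is $\Spec k'[[X_1,\dots,X_s]]$. On this fibre the complex is acyclic, by Proposition \ref{prop:patch}(d) and Lemma \ref{lem:app}.

We use the following criterion \cite[Theorem 22.5]{Mat86}. Over a flat local extension of Noetherian local rings, a map of finite free modules which is injective on the closed fibre is injective, and its cokernel is flat over the base. The same is true if the source is only finitely generated. Apply this to the differentials in turn, starting from the left. It shows that $\cK(\widetilde A,r)$ is acyclic on $\bG_B$ and that its final cokernel is flat over $\bG$. Such a resolution remains a resolution after any base change.
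\end{proof}

\section{The classification of Euler systems}\label{S:class}

From now on $R$ is flat over $\Zp$.

\subsection{Blowing up the Euler factors}\label{S:blow}
For $v\in W$, put $N_v(y)=((1+y)^{\#\Delta_v}-1)/y$ and
\[
\cA_v=\Zp[x,y]/(yN_v(y))=\Zp[\Delta_v][x].
\]
Let $Y_v\subseteq\PP^1_{\cA_v}$ be the closed subscheme given, in homogeneous coordinates $[x':y']$, by
\[
xy'=yx',\qquad N_v(y)\,y'=0.
\]
There is a map $\cO_{Y_v}(1)\to\cO_{Y_v}$ sending $x'$ to $x$ and $y'$ to $y$.

\begin{lemma}\label{lem:Yv}
The scheme $Y_v$ is flat over $\Zp$, and $\cO_{Y_v}(1)\to\cO_{Y_v}$ is injective. Moreover $H^0(Y_v,\cO)=\cA_v$, and $H^1(Y_v,\cO(j))=0$ for $j\ge-1$.
\end{lemma}

\begin{proof}
The chart $x'=1$ has ring $\Zp[x,y']/(y'N_v(xy'))$. The chart $y'=1$ has ring $\Zp[y,x']/(N_v(y))$. The polynomial $N_v$ is monic and $N_v(0)\ne0$. So $p$ and $x$ are non-zero-divisors on the first chart, and $p$ and $y$ are non-zero-divisors on the second. This proves the first two claims.

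The functor $H^1$ is right exact on coherent sheaves on $\PP^1_{\cA_v}$, which gives the last claim. The ideal sheaf of $Y_v$ is a quotient of $\cO(-1)^2$, so its $H^1$ vanishes too. Hence $\cA_v\to H^0(Y_v,\cO)$ is surjective. It is injective because $Y_v\to\Spec\cA_v$ is an isomorphism where $x$ is invertible.
\end{proof}

Let $\cA=\bigotimes_{v\in W}\cA_v$, the tensor product being over $\Zp$. Map it to $B_0$ by sending the variables of $\cA_v$ to $x_v$ and $y_v$. By \eqref{eq:flat} and the flatness of $R$ over $\Zp$, the ring $B$ is flat over $\cA$. Put
\[
Y=\Big(\prod_{v\in W}Y_v\Big)\times_\cA B_0.
\]
For $\mathbf j=(j_v)_{v\in W}$, let $\cO(\mathbf j)$ be the corresponding line bundle on $Y_B$. By Lemma \ref{lem:Yv} and flatness, $\cO(\mathbf 1)$ maps isomorphically onto the ideal sheaf generated by $\prod_v(x_v,y_v)$.

\begin{lemma}\label{lem:coh}
We have $H^0(Y_B,\cO)=B$. If $j\ge1$, all $j_v\ge0$ and $\sum_vj_v\le j$, then $H^j(Y_B,\cO(-\mathbf j))=0$.
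\end{lemma}

\begin{proof}
The cohomology is computed by the tensor product over $\Zp$ of the two-term \v Cech complexes of the factors, followed by the flat base change $\cA\to B$. If $j_v\le1$, Lemma \ref{lem:Yv} shows that the factor at $v$ is quasi-isomorphic to a flat $\Zp$-module in degree $0$. This gives the first claim. It also shows that the cohomology vanishes in degrees above $\#\{v:j_v\ge2\}$, and this number is at most $j/2$.
\end{proof}

On $Y$ we take $\lambda_v=(x',y')\colon\cO^2\to\cO_{Y_v}(1)$ for $v\in W$. Then $A$ is the composite of
\[
A_Y=\big(A',(\lambda_v\circ\loc_v)_{v\in W}\big)\colon P\longrightarrow Q_Y=Q'\oplus\bigoplus_{v\in W}\cO_{Y_v}(1)
\]
with an injection $Q_Y\to Q$ of sheaves on $Y_B$. After choosing a basis of $Q'$, we have $\det Q_Y=\cO(\mathbf 1)$.

\begin{lemma}\label{lem:lift}
The class $\tilde c_m$ is a global section of $\bigwedge^rP\otimes\cO(\mathbf 1)$. It is killed by the map to $\bigwedge^{r-1}P\otimes Q_Y\otimes\cO(\mathbf 1)$ induced by $A_Y$.
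\end{lemma}

\begin{proof}
By Proposition \ref{prop:patch}(b), the coordinates of $\tilde c_m$ lie in $(x_v,y_v)B$ for every $v\in W$. Since $\cA_v=\Zp\oplus(x,y)\cA_v$, the intersection of the corresponding ideals of $\cA$ equals their product. By flatness the same holds in $B$. This proves the first claim. The second follows from Proposition \ref{prop:patch}(a), because $Q_Y\otimes\cO(\mathbf 1)\to Q$ is injective.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $m$ and patch $c$ in Case I. The quotients $\lambda_v$ define a morphism $Y\to\bG$, under which $\widetilde A$ pulls back to $A_Y$. By Proposition \ref{prop:exact}, the sequence
\[
\cdots\to\cK_1(\mathbf 1)\to\cK_0(\mathbf 1)\to{\textstyle\bigwedge^r}P\otimes\cO(\mathbf 1)\to{\textstyle\bigwedge^{r-1}}P\otimes Q_Y\otimes\cO(\mathbf 1)
\]
of sheaves on $Y_B$ is exact. Since $\det Q_Y=\cO(\mathbf 1)$, we have
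\[
\cK_j(\mathbf 1)={\textstyle\bigwedge^{q+r+j}}P\otimes(\Sym^jQ_Y)^*.
\]
This is a sum of line bundles $\cO(-\mathbf j)$ with $j_v\ge0$ and $\sum_vj_v\le j$. So $H^j(Y_B,\cK_j(\mathbf 1))=0$ for all $j\ge1$, by Lemma \ref{lem:coh}.

Let $\mathcal Z_j$ be the image of $\cK_j(\mathbf 1)$ in the next term. We have exact sequences $0\to\mathcal Z_{j+1}\to\cK_j(\mathbf 1)\to\mathcal Z_j\to0$. Descending induction gives $H^j(\mathcal Z_j)=0$ for $j\ge1$. Therefore
\[
{\textstyle\bigwedge^{q+r}}P=H^0(Y_B,\cK_0(\mathbf 1))\longrightarrow H^0(Y_B,\mathcal Z_0)
\]
is surjective. By Lemma \ref{lem:lift}, $\tilde c_m$ lies in the target. So $\tilde c_m$ is the contraction of an element of $\bigwedge^{q+r}P$ with the wedge of the $q$ rows of $A$. Use the isomorphism $\bigwedge^{q+r}P\cong\bigwedge^{d-r}P^*\otimes\det P$ and Proposition \ref{prop:patch}(a). We get
\[
\tilde c_m=\widetilde\Phi\ct\tilde\beta_m\qquad\text{for some }\widetilde\Phi\in{\textstyle\bigwedge^{d-r}}P^*.
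\]

Let $m'\mid m$. By \eqref{eq:flat}, every $x_v$ is a non-zero-divisor in $B\otimes_{R_m}R_{m'}$. So Proposition \ref{prop:patch}(b) gives $\tilde c_{m'}=\widetilde\Phi\ct\tilde\beta_{m'}$. By Proposition \ref{prop:patch}(c) and the surjectivity of $\pi$, the element $\pi\widetilde\Phi$ belongs to
\[
\mathcal S_m=\Big\{\Psi\in{\textstyle\bigwedge^{d-r}}F_m:\ \text{the image of }\Psi\text{ contracts }\beta_{m'}\text{ to }c_{m'}\text{ for all }m'\mid m\Big\}.
\]
The $\mathcal S_m$ thus form an inverse system of non-empty compact sets. Any element of its limit is the required $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) The maps $F_{m\ell}\to F_m$ are surjective, so every element of $\bigwedge^{d-r}F_1$ extends to a Perrin-Riou functional. The first claim now follows from Theorem \ref{thmA}.

Let $R$ be a discrete valuation ring, and let $A\colon P\to Q$ represent $C_1$. If $H^2(C_1)$ is infinite, then both $\beta_1$ and the Fitting ideal vanish. Otherwise $P=P_1\oplus H^1(C_1)$, where $H^1(C_1)$ has rank $d$ and $\det(A|_{P_1})$ generates the Fitting ideal. Then $\beta_1$ is $\det(A|_{P_1})$ times a basis of $\bigwedge^dH^1(C_1)$, and the second claim follows.

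(ii) The constructions of \S2 do not require flatness, and they commute with the base change $R'\to R$. So we may take $\beta$ to be the image of a basic system $\beta'$ for $T'$. The maps $\bigwedge^{d-r}F'_m\to\bigwedge^{d-r}F_m$ are surjections of compact modules, so they remain surjective in the limit. Write $c=\Phi\ct\beta$ and lift $\Phi$ to $\Phi'$. Then $\Phi'\ct\beta'$ lifts $c$.
\end{proof}

\section{Analytic Euler systems and signed splitting}

Throughout this section the hypotheses of Case II are in force.

\subsection{Identifying the functional}
We first show that a local condition at $p$ allows us to prescribe $\Phi$ up to a scalar. The condition need not be a direct summand of $H_p$.

\begin{proposition}\label{prop:local}
Let $\phi_1,\dots,\phi_{d-1}\in H_p^*$, and suppose that $\phi_1\wedge\dots\wedge\phi_{d-1}=a\phi$ for a non-zero-divisor $a\in\Omega_p$. Suppose that the ideal $\mathfrak c\subseteq\Omega_p$ generated by the coordinates of $\phi$ is the unit ideal or has grade at least $2$. If $c\in\ES_1(T)$ is killed by every $\phi_i$, then $c=u\,\phi\ct\beta$ for a unique $u\in R_\infty$.
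\end{proposition}

\begin{proof}
Fix $m$ and patch $c$ in Case II. Let $Y$ be as in \S\ref{S:blow}, and let $Y^\circ\subseteq Y$ be the complement of the zero locus of $\mathfrak c$. Since $B$ is flat over $\Omega_p$, the hypothesis on $\mathfrak c$ holds for $\mathfrak cB$. So functions on the complement of its zero locus in $\Spec B$ extend uniquely to $\Spec B$. With Lemma \ref{lem:coh}, this gives $H^0(Y_B^\circ,\cO)=B$.

The element $\phi$ satisfies the Pl\"ucker relations, because $a\phi$ does. On $Y^\circ$ it therefore defines a quotient $\lambda_p\colon D_p^1\otimes\cO\to\mathcal E_p$ of rank $d-1$, together with a trivialisation of $\det\mathcal E_p$. This gives a morphism $Y^\circ\to\bG$.

By Proposition \ref{prop:patch}(e), the contraction of $a\phi$ with $\loc_p\tilde c_m$ is zero. By flatness, $a$ is a non-zero-divisor in $B$. Hence $\lambda_p(\loc_p\tilde c_m)=0$. By Lemma \ref{lem:lift}, $\tilde c_m$ is thus a section of $P\otimes\cO(\mathbf 1)$ killed by $\widetilde A$.

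Proposition \ref{prop:exact}, with $r=d'=1$, gives an exact sequence on $Y^\circ_B$
\[
0\longrightarrow\cO\longrightarrow P\otimes\cO(\mathbf 1)\xrightarrow{\ \widetilde A\ }\widetilde Q\otimes\cO(\mathbf 1).
\]
Up to a unit, the first map sends $1$ to $\loc_p^*(\phi)\ct\tilde\beta_m$. So $\tilde c_m=\tilde u\,\loc_p^*(\phi)\ct\tilde\beta_m$ for some $\tilde u\in B$. The last paragraph of the proof of Theorem \ref{thmA} now produces $u$.

For uniqueness, suppose that $u\,\phi\ct\beta=0$. Proposition \ref{prop:patch}(f) and the injectivity of the first map above give $\tilde u=0$. Hence $u_m=0$ for every $m$.
\end{proof}

\subsection{Regulators and logarithmic matrices}
Let $R=\Lambda=\cO[[t]]$, and write $\Omega_p=\Lambda[[U]]$. For $0<\rho<1$ with $\rho\in p^\QQ$, put $\|\sum a_jt^j\|_\rho=\sup_j|a_j|\rho^j$. For vectors, for elements of group rings and for power series in $U$, take the supremum over all coefficients.

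We write $f=O(\log^h)$ if $\|f\|_\rho/\|\log(1+t)\|_\rho^h$ is bounded as $\rho\to1$. We write $f=o(\log^h)$ if this ratio tends to zero, and $f\gg\log^h$ if it is bounded away from zero.

\begin{defn}\label{def:reg}
A \emph{regulator} with slopes $h_1,\dots,h_n$ is a vector of functionals $\cL=M\cdot\Col$ on $H_p$, where:
\begin{itemize}
\item $\Col\colon H_p\to\Omega_p^n$ is $\Omega_p$-linear, and its cokernel is killed by a non-zero $\delta\in\Lambda$;
\item $M$ is an $n\times n$ matrix over $\cH$, whose $i$-th row is $O(\log^{h_i})$, and $\det M\gg\log^{h_1+\dots+h_n}$.
\end{itemize}
\end{defn}

\begin{remark}
The motivating example is a branch $T$ of the cyclotomic deformation of a representation which is crystalline at $p$. Suppose that its Hodge--Tate weights are non-negative, that it has no unramified quotient at $p$, and that $\varphi$ is diagonalisable over $E$, with eigenvalues $\alpha_i^{-1}$. Write Perrin-Riou's regulator over the unramified tower \cite{LZ14} in an eigenbasis, after choosing a basis of the Yager module. The theory of Wach modules \cite{LLZ10,LLZ11} puts it in the above form, with $h_i=\operatorname{ord}_p(\alpha_i)$. For Rankin--Selberg products the matrix $M$ is made explicit in \cite[\S\S4--5]{BLLV}.
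\end{remark}

The coordinates of $\cL_I$ are power series in $U$ with coefficients in $\cH$. We let $G_I\in\cH$ be an element whose divisor is the minimum of the divisors of all these coefficients. It exists by Lazard's theorem, since $E$ is discretely valued.

The next definition follows \cite[\S3.2]{BLLV}.

\begin{defn}
An \emph{analytic Euler system} of rank one is a family
\[
c_m\in\Hom_{\Lambda[\Delta_m]}(F_m,\cH[\Delta_m])=\cH\otimes_\Lambda H^1(C_m)
\]
satisfying the norm relations, such that $\|c\|_\rho=\sup_m\sup_{\xi\in F_m}\|c_m(\xi)\|_\rho$ is finite for every $\rho$.
\end{defn}

\subsection{Proof of Theorem \ref{thmC}}
We may assume that $c\ne0$. Fix $\rho$, and choose a finite Galois extension $E'/E$ containing an element $\varpi$ with $|\varpi|=\rho$. Let $R_\rho=\cO_{E'}[[t/\varpi]]$. This is a coefficient ring flat over $\Zp$, and our hypotheses hold for $T\otimes_\Lambda R_\rho$.

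Choose $a,b\in E'$ with $|a|=\|\cL_I/G_I\|_\rho$ and $|b|=\|c\|_\rho$. Then $c/b$ is an Euler system for $T\otimes R_\rho$. The element $\phi=\cL_I/(aG_I)$ has coordinates in the regular local ring $R_\rho[[U]]$.

We claim that these coordinates have no common prime factor. By Laplace expansion, such a factor would divide a power of $p$ times $\det M\cdot\det\Col$. Since $\det\Col$ divides $\delta^n$, it would divide a non-zero element of $R_\rho$. So it would be either a uniformiser of $E'$ or a distinguished polynomial in $t/\varpi$. The first is excluded by the choice of $a$, and the second by the choice of $G_I$. This proves the claim. The coordinates therefore generate the unit ideal or an ideal of grade at least $2$.

Apply Proposition \ref{prop:local} over $R_\rho$, taking the $\phi_i$ to be the $\cL_i$ for $i\in I$, multiplied by a large power of $p$. We obtain a unique $u\in\big(\varprojlim_mR_\rho[\Delta_m]\big)[1/p]$ such that $G_Ic=u\,\cL_I\ct\beta$. It satisfies
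\begin{equation}\label{eq:bound}
\|u_m\|_\rho\le|b/a|=\|G_Ic\|_\rho/\|\cL_I\|_\rho\qquad\text{for all }m.
\end{equation}
By uniqueness, the power series $u_m$ do not depend on $\rho$ or on $E'$, and they are fixed by $\Gal(E'/E)$. So $u_m\in\cH[\Delta_m]$, and \eqref{eq:bound} holds for every $\rho$.

Laplace expansion also gives
\[
\|\delta\|_\rho^n\,\|\det M\|_\rho\ \le\ \|\det M\cdot\det\Col\|_\rho\ \le\ \|\cL_I\|_\rho\prod_{i\notin I}\|\cL_i\|_\rho .
\]
By Definition \ref{def:reg}, it follows that $\cL_I\gg\log^{h_I}$.

If $G_Ic=O(\log^{h_I})$, then \eqref{eq:bound} bounds the coefficients of all the $u_m$ by one constant. So $u\in R_\infty[1/p]$, and $z=u\beta$ satisfies $G_Ic=\cL_I\ct z$. Any other such $z$ is a multiple of $\beta$ by Theorem \ref{thmA}, and so equals $u\beta$ by the uniqueness of $u$. The signed splitting follows from $\cL_I=\sum_J\det(M_{I,J})\Col_J$. This proves (i).

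If $G_Ic=o(\log^{h_I})$, then $\|u_m\|_\rho\to0$ as $\rho\to1$. But $\|u_m\|_\rho$ is non-decreasing in $\rho$. So $u=0$, and hence $c=0$. This proves (ii). \qed

\appendix
\section{Determinantal complexes}\label{app}

Let $A\colon P\to Q$ be a map of free modules of ranks $q+d$ and $q$ over a Noetherian ring, and let $1\le r\le d$. There is a canonical complex $\cK(A,r)$,
\[
0\to\cK_{d-r}\to\dots\to\cK_0\to{\textstyle\bigwedge^r}P\to{\textstyle\bigwedge^{r-1}}P\otimes Q\to\dots\to\Sym^rQ,
\]
with
\[
\cK_j={\textstyle\bigwedge^{q+r+j}}P\otimes(\Sym^jQ)^*\otimes\det Q^*.
\]
The map $\cK_0\to\bigwedge^rP$ is contraction with $\bigwedge^qA$. For $r=1$ this is the Buchsbaum--Rim complex. The construction commutes with base change, and makes sense for vector bundles.

We call the complex \emph{acyclic} if it is exact except at the last term. It is acyclic whenever the ideal of $q\times q$ minors of $A$ is the unit ideal or has grade at least $d+1$ \cite[Theorem A2.10]{Eis95}.

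Now take the ring $k'[[X_1,\dots,X_s]]$, with $k'$ a finite field. Write $A\equiv A_0+\sum_iX_iA_i$ modulo terms of higher degree. Call $A$ \emph{non-degenerate} if the following holds over every finite extension of $k'$: for all non-zero $x\in\ker A_0$ and non-zero $y\in(\coker A_0)^*$, some $y(A_ix)$ is non-zero. This is Eisenbud's $1$-genericity \cite{Eis88} for the linear part. The following argument is the standard one.

\begin{applemma}\label{lem:app}
If $A$ is non-degenerate, then $\cK(A,r)$ is acyclic for $1\le r\le d$.
\end{applemma}

\begin{proof}
Let $b=\dim\coker A_0$, so that $\dim\ker A_0=b+d$. If $b=0$, the minors generate the unit ideal. Suppose that $b\ge1$. Row and column operations split off an identity block. What remains is a $b\times(b+d)$ matrix with no constant term and the same ideal of maximal minors. Its linear part $A_{\mathrm{lin}}(X)$ is the map $\ker A_0\to\coker A_0$ induced by $\sum_iX_iA_i$.

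For each $y\ne0$ over $\overline{k'}$, non-degeneracy says that $yA_{\mathrm{lin}}(X)=0$ imposes $b+d$ independent linear conditions on $X$. As $[y]$ varies in $\PP^{b-1}$, we see that the locus where $A_{\mathrm{lin}}$ has rank less than $b$ has dimension at most
\[
(b-1)+(s-b-d)=s-d-1.
\]
The non-zero maximal minors of $A_{\mathrm{lin}}$ are initial forms of maximal minors of the full matrix. So the ideal of the latter has height at least $d+1$. The ring is regular, so height and grade agree.
\end{proof}

\end{document}
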